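\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\bR{\mathbb{R}}
\def\bP{\mathbb{P}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\fa{\mathfrak{a}}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Green function]{Green functions of non-stationary Stokes systems in bounded and exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Green function of the non-stationary Stokes system with the no-slip condition satisfies the Oseen bound $|G(t,x,y)|\le C(\sqrt t+|x-y|)^{-d}$ for all $t>0$ in every bounded or exterior $C^{1,\beta}$ domain in $\bR^d$, $d\ge2$. More generally, we treat Lipschitz domains and measurable coefficients for which stationary solutions are H\"older continuous. In that setting we obtain a family of pointwise bounds, each of which is equivalent to a boundary H\"older estimate for the Neumann Laplacian. The Oseen bound corresponds to the Lipschitz estimate. The theory applies to the classical system in all three-dimensional Lipschitz domains, and to all measurable coefficients in two dimensions.
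\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Green function of the problem
\begin{equation}\label{stokes}
\left\{
\begin{aligned}
\partial_tu-\cL u+\nabla p=0,\quad \dv u=0&\quad\text{in }(0,\infty)\times\Omega,\\
u=0&\quad\text{on }(0,\infty)\times\partial\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\bR^d$, $d\ge2$, and $\cL u=D_i(A^{ij}D_ju)$. The $A^{ij}=A^{ij}(x)$ are real measurable $d\times d$ matrices on $\bR^d$ such that, for some $\kappa\in(0,1]$,
\[
|A^{ij}|\le\kappa^{-1},\qquad \sum_{i,j}A^{ij}\xi_j\cdot\xi_i\ge\kappa\sum_i|\xi_i|^2\quad\text{for all }\xi_i\in\bR^d .
\]
The Green function $G(t,x,y)$ is the kernel of $e^{-t\cA}\bP$, where $\cA$ is the Stokes operator associated with $\cL$ and $\bP$ is the Helmholtz projection. For $\cL=\Delta$ and $\Omega=\bR^d$ it is Oseen's tensor \cite{Os}, which satisfies
\begin{equation}\label{oseen}
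|G(t,x,y)|\le C(\sqrt t+|x-y|)^{-d}.
\end{equation}
In the half space, Solonnikov \cite{So} estimated a kernel that represents solutions with solenoidal data. The bound \eqref{oseen} for the full kernel, along with bounds for its derivatives, was proved by Kang--Lai--Lai--Tsai \cite{KLLT}. Both works use explicit formulas. To our knowledge, \eqref{oseen} has remained open in bounded and exterior domains, even for $\cL=\Delta$ and smooth boundaries.

We prove \eqref{oseen} in these domains and identify the geometric condition behind it. Suppose that stationary solutions are H\"older continuous up to the boundary. Then \eqref{oseen} holds if and only if harmonic functions with zero Neumann data satisfy a boundary Lipschitz estimate. If they satisfy only a $C^\alpha$ estimate, as they do in every Lipschitz domain, then \eqref{oseen} holds with explicit boundary factors, and this implication can also be reversed; see Theorems \ref{T1} and \ref{T2}. For example, when $\cL=\Delta$, the Oseen bound holds in all bounded or exterior $C^{1,\beta}$ domains and in all bounded convex domains in $\bR^3$. It fails in every polygon with a reentrant corner.

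Earlier estimates in such domains concern operator norms. Analyticity of the Stokes semigroup in spaces of bounded functions was proved by Abe--Giga \cite{AG} in smooth domains, by Geng--Shen \cite{GS} in $C^1$ domains and planar Lipschitz domains, and by Shen \cite{Sh26} in three-dimensional Lipschitz domains. Binz--Gaudin \cite{BG} developed an $L_1$ theory in bounded $C^{1,\beta}$ domains. For $L_p$--$L_q$ decay in smooth exterior domains, see Iwashita \cite{Iw}, Dan--Shibata \cite{DS}, and Maremonti \cite{Ma}. Tolksdorf--Watanabe \cite{TW} treat exterior Lipschitz domains for a restricted range of exponents. For measurable coefficients in $\bR^d$, off-diagonal estimates in integral form are due to Tolksdorf \cite{To} and Haardt \cite{Ha}.

Our starting point is the method by which Choi--Dong--Kim \cite{CDK} estimated Green functions of stationary Stokes systems, which builds on \cite{GW,HK,KK}. One replaces the pole by an average over a small ball and estimates the resulting approximated Green function by duality, using local boundedness for the adjoint system. The pressure is handled by solving the divergence equation locally. This method cannot be applied to \eqref{stokes} directly, because local boundedness is false: $u=c(t)\nabla q(x)$ is a local solution for $\cL=\Delta$ whenever $q$ is harmonic, whatever $c$ is. We apply it to the resolvent system instead, as Auscher \cite{Au} did for heat kernels of elliptic operators.

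The resolvent parameter introduces a length $r=|\lambda|^{-1/2}$. Above this length the solutions do not decay exponentially, and stationary estimates give no useful control. The new ingredient is Lemma \ref{darcy}: at a scale $R\ge r$, a local solution differs from the gradient of a harmonic function with zero Neumann data by a relative error of order $(r/R)^{1/2}$. These errors are summable over scales, so the resolvent system inherits the regularity of the Neumann problem with no loss in the exponent. Comparison with a limiting equation at each scale is an idea from homogenization \cite{AL,Sh17,Sh22}, and we sum the comparisons as in Wang's proof of the Schauder estimates \cite{Wa}. The Neumann problem also plays a central role in the pressure estimates of \cite{AG}.

The results are stated in Section \ref{S2}. Section \ref{S3} contains the local estimates, Section \ref{S4} the bounds for approximated Green functions, and Section \ref{S5} the proofs of the theorems. The Appendix verifies the assumptions in concrete cases.

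\section{Main results}\label{S2}

The domain $\Omega$ is of one of three types:
\begin{enumerate}[(I)]
\item a bounded Lipschitz domain;
\item an exterior Lipschitz domain, that is, one with nonempty compact complement;
\item $\bR^d$, or the region above the graph of a Lipschitz function.
\end{enumerate}
In the first two cases we scale so that $\partial\Omega\subset B_1=B_1(0)$. We then fix $M$ and $R_0\in(0,1]$ such that, in each ball $B_{R_0}(z)$ with $z\in\partial\Omega$, the domain is, after a rigid motion, the region above a graph with Lipschitz constant $M$. In case (III), $M$ is the Lipschitz constant of the graph and $R_0=\infty$. We write
\[
\Omega_R(x)=\Omega\cap B_R(x),\quad \delta(x)=\dist(x,\bR^d\setminus\Omega),\quad \av{g}_B=\Big(\frac1{|B|}\int_B|g|^2\Big)^{1/2},
\]
with $\delta\equiv\infty$ if $\Omega=\bR^d$. Vector fields on $\Omega$ are extended by zero and may be complex valued.

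For an open set $U$, let $V(U)$ be the space of divergence free $\phi\in W^1_2(\bR^d)^d$ that vanish a.e.\ outside $U$. Put $V=V(\Omega)$, let $H$ be the closure of $V$ in $L_2$, and let $\bP$ be the orthogonal projection of $L_2(\Omega)^d$ onto $H$. The Stokes operator $\cA$ is the operator in $H$ associated with the form
\[
\fa(u,\phi)=\int A^{ij}D_ju\cdot D_i\phi\,dx,\qquad u,\phi\in V.
\]
The semigroup $e^{-t\cA}$ is bounded and analytic. Objects associated with the transposed form $\fa(\phi,u)$ carry an asterisk.

We call $u\in W^1_2(B_R(x))^d$ a \emph{solution with force $f$ in $B_R(x)$} if $\dv u=0$, $u=0$ a.e.\ outside $\Omega$, and
\[
\fa(u,\phi)=\int f\cdot\phi\,dx\quad\text{for all }\phi\in V(\Omega_R(x)).
\]
This is the weak form of $-\cL u+\nabla p=f$ with the no-slip condition. If $f=-\lambda u$ with $\lambda\in\mathbb C$, we call $u$ a \emph{$\lambda$-solution}.

\begin{definition}[Green function]
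A Green function is a continuous map $G:(0,\infty)\times\Omega\times\Omega\to\bR^{d\times d}$ such that $G(t,x,\cdot)\in L_2(\Omega)$ and, for all $t>0$ and $f\in L_2(\Omega)^d$,
\[
e^{-t\cA}\bP f(x)=\int_\Omega G(t,x,y)f(y)\,dy\quad\text{for a.e. }x\in\Omega.
\]
\end{definition}

There is at most one such map. Our first assumption concerns the stationary system.

\begin{assumption}[$\mu$]\label{AS}
There are $\mu\in(0,1]$ and $A_0>0$ such that every $0$-solution $u$ in a ball $B_R(x)$, where $x\in\bR^d$ and $R\le R_0$, satisfies
\[
\|u\|_{L_\infty(B_{R/2}(x))}+R^\mu[u]_{C^\mu(B_{R/2}(x))}\le A_0\av{u}_{B_R(x)}.
\]
If $\Omega$ is of type (II), this also holds for all $R>0$ with $\bR^d$ in place of $\Omega$. The same is required of $\cL^*$.
\end{assumption}

The second assumption involves only the domain.

\begin{assumption}[$\alpha$]\label{AN}
There are $\alpha\in(0,1]$ and $A_1>0$ with the following property. If $z\in\partial\Omega$, $0<\rho\le R\le R_0$, and $q\in W^1_2(\Omega_R(z))$ satisfies $\int_\Omega\nabla q\cdot\nabla\psi\,dx=0$ for all $\psi\in C_0^\infty(B_R(z))$, then
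\[
\int_{\Omega_\rho(z)}|\nabla q|^2\,dx\le A_1\Big(\frac\rho R\Big)^{d-2+2\alpha}\int_{\Omega_R(z)}|\nabla q|^2\,dx .
\]
\end{assumption}

Every $\Omega$ satisfies Assumption \ref{AN} for some $\alpha>0$; see the Appendix. Set
\[
\omega(x,\rho,R)=\Big(1+\frac{\min\{R,R_0\}}{\rho+\delta(x)}\Big)^{1-\alpha},\qquad \ell_t=\min\{\sqrt t,R_0\},
\]
\[
\Phi_\alpha(t,x,y)=R^{-d}\,\omega(x,\sqrt t,R)\,\omega(y,\sqrt t,R),\quad\text{where }R=\sqrt t+|x-y|.
\]
In particular, $\Phi_1(t,x,y)=(\sqrt t+|x-y|)^{-d}$. We denote by $\Delta^x_h$ and $\Delta^y_h$ the differences with step $h$ in $x$ and in $y$. The notation $a\lesssim b$ means $a\le Cb$, where $C$ depends only on $d$, $\kappa$, $\Omega$, the constants in the assumptions being used, and the order of any time derivative.

\begin{theorem}\label{T1}
Under Assumptions \ref{AS} $(\mu)$ and \ref{AN} $(\alpha)$, the Green functions $G$ of $\cL$ and $G^*$ of $\cL^*$ exist, and $G(t,x,y)=G^*(t,y,x)^\top$. The extension of $G$ by zero is continuous on $(0,\infty)\times\bR^d\times\bR^d$ and smooth in $t$. For all $t>0$, $x,y\in\bR^d$, integers $n\ge0$, and $|h|,|h'|\le\ell_t/4$, we have:
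\begin{enumerate}[$i)$]
\item $|\partial_t^nG(t,x,y)|\lesssim t^{-n}\Phi_\alpha(t,x,y)$.
\item $|\Delta^x_h\partial_t^nG(t,x,y)|+|\Delta^y_h\partial_t^nG(t,x,y)|\lesssim t^{-n}(|h|/\ell_t)^\mu\Phi_\alpha(t,x,y)$.
\item $|\Delta^x_h\Delta^y_{h'}\partial_t^nG(t,x,y)|\lesssim t^{-n}(|h||h'|/\ell_t^2)^\mu\Phi_\alpha(t,x,y)$.
\end{enumerate}
If $\Omega$ is bounded, each right-hand side may be multiplied by $e^{-ct}$ for some $c>0$.
\end{theorem}

The next theorem shows that Assumption \ref{AN} is necessary, with the same exponent.

\begin{theorem}\label{T2}
Let $\alpha\in(0,1]$. If the Green function exists and $|G(t,x,y)|\le C\Phi_\alpha(t,x,y)$ for $0<t<1$ and $x,y\in\Omega$, then Assumption \ref{AN} $(\alpha)$ holds.
\end{theorem}

An averaged form of the bound holds for arbitrary measurable coefficients in every dimension.

\begin{theorem}\label{T3}
Under Assumption \ref{AN} $(\alpha)$ alone, if $t>0$, $x,y\in\Omega$, and $f\in L_2(\Omega)^d$ vanishes outside $B_{\sqrt t}(y)$, then
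\[
\|e^{-t\cA}\bP f\|_{L_2(B_{\sqrt t}(x))}\lesssim t^{d/2}\Phi_\alpha(t,x,y)\|f\|_{L_2(\Omega)}.
\]
\end{theorem}

Combining Theorem \ref{T1} with the Appendix gives the following unconditional statements. Here $\beta\in(0,1]$ is arbitrary.

\begin{corollary}\label{C1}
The bound \eqref{oseen} holds for all $t>0$ and $x,y\in\Omega$ in each of these cases:
\begin{enumerate}[$(a)$]
\item $\cL=\Delta$, $d\ge2$, and $\Omega$ is a bounded or exterior $C^{1,\beta}$ domain. In this case we also have $\ell_t|D_xG|+\ell_t|D_yG|+\ell_t^2|D_xD_yG|\lesssim\Phi_1$.
\item $\cL=\Delta$, $d=3$, and $\Omega$ is bounded and convex.
\item $d=2$, the coefficients are arbitrary, and $\Omega$ is $\bR^2$, a bounded convex domain, or a bounded or exterior $C^{1,\beta}$ domain.
\item The coefficients are in VMO and $\Omega$ is a bounded $C^{1,\beta}$ domain.
\end{enumerate}
It holds for $t\ge1$ in every exterior Lipschitz domain if $d=2$, or if $d=3$ and $\cL=\Delta$. In all these cases, for the stated values of $t$,
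\[
\|e^{-t\cA}\bP f\|_{L_q(\Omega)}\le C_{p,q}\,t^{-\frac d2(\frac1p-\frac1q)}\|f\|_{L_p(\Omega)},\qquad 1\le p<q\le\infty,\quad f\in L_p\cap L_2 .
\]
\end{corollary}

\begin{remark}
The decay in \eqref{oseen} cannot be improved by a positive power of $\sqrt t/|x-y|$. Otherwise, letting $t\to0$ would show that $\bP$ is a local operator. If a polygon has an interior angle $\vartheta>\pi$, the function $\rho^{\pi/\vartheta}\cos(\pi\varphi/\vartheta)$, in polar coordinates at the vertex, violates Assumption \ref{AN} for every $\alpha>\pi/\vartheta$. By Theorem \ref{T2}, \eqref{oseen} fails there.
\end{remark}

\begin{remark}
We do not estimate the pressure kernel, and the coefficients do not depend on time. For general Lipschitz domains with $d\ge4$, Assumption \ref{AS} remains a hypothesis of Theorem \ref{T1}, even when $\cL=\Delta$.
\end{remark}

\section{Auxiliary results}\label{S3}

Since $\fa$ is sectorial, there is $\theta\in(\pi/2,\pi)$ such that
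\begin{equation}\label{coer}
|\lambda|\|\phi\|_{L_2}^2+\|D\phi\|_{L_2}^2\lesssim\Big|\lambda\int|\phi|^2\,dx+\fa(\phi,\bar\phi)\Big|
\end{equation}
for all $\phi\in W^1_2(\bR^d)^d$ and $\lambda\in\Sigma:=\{\lambda\ne0:|\arg\lambda|\le\theta\}$. For $\lambda\in\Sigma$ we always write
\[
r=|\lambda|^{-1/2},\qquad \|u\|_{\lambda,U}^2=\int_U\big(|u|^2+r^2|Du|^2\big)\,dx,\qquad \|u\|_\lambda=\|u\|_{\lambda,\bR^d}.
\]
We shall use the discrete Gronwall inequality for nonnegative numbers:
\begin{equation}\label{gron}
m_j\le Cm_0+C\sum_{k<j}\varepsilon_km_k\ \ (1\le j\le J)\quad\Longrightarrow\quad m_J\le Cm_0\exp\Big(C\sum_{k<J}\varepsilon_k\Big).
\end{equation}

In graph coordinates centered at $z\in\partial\Omega$, let
\[
Z_s=\{y:|y'|<s,\ |y_d|<(2M+2)s\},\qquad N=2M+3,
\]
so that $B_s(z)\subset Z_s\subset B_{Ns}(z)$. If $2Ns\le R_0$, then $\Omega\cap Z_s$ and $\Omega\cap(Z_{2s}\setminus\overline{Z_s})$ are connected Lipschitz domains, and the first is star-shaped with respect to a ball. After dilation by $1/s$, their Lipschitz character is controlled by $d$ and $M$.

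In the next two lemmas, $U$ is a bounded Lipschitz domain and $\delta_U=\dist(\cdot,\partial U)$. The constant $C$ depends only on the Lipschitz character of the dilate of $U$ with diameter one. The first lemma is Bogovski\u\i's theorem \cite[Section III.3]{Ga} combined with Hardy's inequality.

\begin{lemma}\label{bog}
If $g\in L_2(U)$ has mean zero, there is $b\in\mathring W^1_2(U)^d$ with $\dv b=g$ and $\|b/\delta_U\|_{L_2(U)}+\|Db\|_{L_2(U)}\le C\|g\|_{L_2(U)}$.
\end{lemma}

\begin{lemma}\label{jk}
Let $U$ be star-shaped with respect to a ball. Let $q\in W^1_2(U)$ be a variational solution of $\Delta q=0$ with Neumann data $g\in L_2(\partial U)$. Then, for all $\tau>0$,
\[
\int_{\{\delta_U<\tau\}}|\nabla q|^2\,dx+\tau^2\int_{\{\delta_U>\tau\}}|D^2q|^2\,dx\le C\tau\|g\|_{L_2(\partial U)}^2 .
\]
\end{lemma}

\begin{proof}
By the Jerison--Kenig theorem \cite{JK,Ke}, the nontangential maximal function of $\nabla q$ has $L_2(\partial U)$ norm at most $C\|g\|_{L_2(\partial U)}$. This bounds the first integral. By interior estimates, the second integral is at most $C\int_{\{\delta_U>\tau/2\}}|\nabla q|^2\delta_U^{-2}$. Apply the first bound on the layers $\{2^{j-1}\tau<\delta_U\le2^j\tau\}$ and sum over $j\ge0$.
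\end{proof}

We first extend the stationary sup bound to all scales.

\begin{lemma}\label{allscales}
Under Assumption \ref{AS}, every $0$-solution $u$ in any ball $B_R(x)$ satisfies $\|u\|_{L_\infty(B_{R/2}(x))}\lesssim\av u_{B_R(x)}$.
\end{lemma}

\begin{proof}
It suffices to bound $|u(x)|$ when $x\in\Omega$ and $u$ is real. For type (III), or for $R$ below any fixed constant, this follows from Assumption \ref{AS}. For type (I) and $R>2$, we have $u\in V$ and $\fa(u,u)=0$, so $u=0$.

Let $\Omega$ be of type (II) and let $R$ be large. If $\delta(x)\ge R/8$, we use the whole space part of Assumption \ref{AS}. Otherwise $|x|\le R/4$, and $B:=B_{R/2}(0)\subset B_R(x)$. Define $w\in V(B)$ by $\fa(w,\phi)=\fa(u,\phi)$ for all $\phi\in V(B)$. Put $h=u-w$ and $m=\av h_B$. Then $h$ solves the homogeneous system in the whole ball $B$. Assumption \ref{AS} and the interior Caccioppoli inequality \cite{GM} give
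\[
\|h\|_{L_\infty(B_{3R/8})}\lesssim m,\qquad \|h-h(0)\|_{W^1_2(B_2)}\lesssim R^{-\mu}m .
\]

Let $c_R=1$ if $d\ge3$ and $c_R=1/\log R$ if $d=2$. We claim that there is $v\in V(B)$ with
\[
v=h\ \text{ in }B_1,\qquad \|Dv\|_{L_2}^2\lesssim c_Rm^2 .
\]
For $d\ge3$, cut off $h$ in $B_2\setminus B_1$ and correct the divergence in this annulus by Lemma \ref{bog}. For $d=2$, do the same with $h-h(0)$ and add $\nabla^\perp\big(\chi(\log|y|/\log R)\,l(y)\big)$. Here $l$ is linear with $\nabla^\perp l=h(0)$, and $\chi$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1/2,\infty)$. The gradient of the added field vanishes unless $1\le|y|\le\sqrt R$, where it is at most $Cm/(|y|\log R)$. The claim follows.

The field $w+v$ lies in $V(B)$ and equals $u$ in $B_1$, so it vanishes outside $\Omega$. It is thus a test function for both $u$ and $h$. Hence $\fa(w,w+v)=0$, and $\|Dw\|_{L_2}^2\lesssim c_Rm^2$. By Poincar\'e's inequality, $\av w_B^2\lesssim R^{2-d}c_Rm^2$. For large $R$ this gives $\av w_B\le m/2$, and so $m\le2\av u_B$. Moreover,
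\[
\|w\|_{L_2(B_1(x))}\lesssim c_R^{-1/2}\|Dw\|_{L_2}\lesssim m .
\]
For $d\ge3$ the first inequality is Sobolev's. For $d=2$ it follows by comparing the means of $w$ on the $O(\log R)$ dyadic annuli about $x$ and applying the Cauchy--Schwarz inequality. Therefore $\|u\|_{L_2(B_1(x))}\lesssim m$. Assumption \ref{AS} in $B_{R_0}(x)$ completes the proof.
\end{proof}

\begin{lemma}\label{local}
Suppose that Assumption \ref{AS} holds.
\begin{enumerate}[$(a)$]
\item If $u$ is a solution with bounded force $f$ in $B_R(x)$ and $R\le R_0$, then
\[
R^\mu[u]_{C^\mu(B_{R/2}(x))}\lesssim\av u_{B_R(x)}+R^2\|f\|_{L_\infty(B_R(x))}.
\]
\item If $\lambda\in\Sigma$, $R\le r$, and $u$ is a $\lambda$-solution in $B_R(x)$, then $u$ is continuous and $\|u\|_{L_\infty(B_{R/2}(x))}\lesssim\av u_{B_R(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a solution with force $f\in L_2$. Fix $x'\in B_{R/2}(x)$, and put $\rho_k=2^{-k-1}R$ and $B^k=B_{\rho_k}(x')$. Let $w_k\in V(\Omega\cap B^k)$ be the solution with force $f$ in $B^k$. The energy estimate gives $\av{w_k}_{B^k}\lesssim\rho_k^2\av f_{B^k}$. For $j\ge1$,
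\begin{equation}\label{tele}
u=(u-w_0)+\sum_{k=0}^{j-2}(w_k-w_{k+1})+w_{j-1}\quad\text{in }B^j .
\end{equation}
Here $u-w_0$ is a $0$-solution in $B^0$, and $w_k-w_{k+1}$ is a $0$-solution in $B^{k+1}$.

In case $(a)$, Assumption \ref{AS} bounds the oscillation of $w_k-w_{k+1}$ on $B^j$ by $C(\rho_j/\rho_k)^\mu\rho_k^2\|f\|_{L_\infty}$, and similarly for $u-w_0$. Summing in \eqref{tele}, we get
\[
\inf_c\av{u-c}_{B^j}\lesssim(\rho_j/R)^\mu\big(\av u_{B_R(x)}+R^2\|f\|_{L_\infty}\big).
\]
Campanato's criterion yields $(a)$.

In case $(b)$, we have $f=-\lambda u$. Lemma \ref{allscales} and \eqref{tele} give
\[
\av u_{B^j}\lesssim\av u_{B^0}+\sum_{k<j}|\lambda|\rho_k^2\av u_{B^k}.
\]
Since $\sum_k|\lambda|\rho_k^2\le1$, the sup bound follows from \eqref{gron} and Lebesgue's differentiation theorem. The force is then locally bounded, so $u$ is continuous by $(a)$.
\end{proof}

We turn to scales larger than $r$. Let $\lambda\in\Sigma$ and let $u$ be a $\lambda$-solution in $B_R(x_0)$. Put $E(s)=\|u\|_{\lambda,B_s(x_0)}^2$. We consider three configurations, each with its own length $\sigma$, exponent $\gamma$, and sets $O_s$:
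\[
\begin{array}{lllll}
(A)& B_R(x_0)\subset\Omega: &\sigma=r,&\gamma=d,&O_s=B_s(x_0);\\
(B)& x_0\in\partial\Omega,\ R\le R_0: &\sigma=r,&\gamma=d-2+2\alpha,&O_s=\Omega_s(x_0);\\
(C)& \Omega\text{ of type (II)},\ x_0=0: &\sigma=1+r,&\gamma=d,&O_s=B_s(x_0).
\end{array}
\]
We say that $q\in W^1_2(O_s)$ is \emph{admissible in $O_s$} if $\int_{O_s}\nabla q\cdot\nabla\psi\,dx=0$ for all $\psi\in C_0^\infty(B_s(x_0))$. In $(A)$ and $(C)$ this means that $q$ is harmonic in the ball. Admissible functions form a linear space. Under Assumption \ref{AN} they satisfy
\begin{equation}\label{qdecay}
\int_{O_\rho}|\nabla q|^2\,dx\lesssim(\rho/s)^\gamma\int_{O_s}|\nabla q|^2\,dx,\qquad0<\rho\le s\le R .
\end{equation}
The following lemma uses neither of the two assumptions.

\begin{lemma}\label{darcy}
Let $c_0=1/(4N)$. In each configuration there is a function $q$, admissible in $O_{c_0R}$, such that $\|\nabla q\|^2_{L_2(O_{c_0R})}\le E(R)$ and
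\[
\int_{O_{c_0R}}\big(|u-\nabla q|^2+r^2|Du|^2\big)\,dx\lesssim\frac\sigma R\,E(R).
\]
\end{lemma}

\begin{proof}
Write $E=E(R)$. We may assume that $\sigma\le c_1R$ for a small constant $c_1$, since otherwise $q=0$ works. In $(A)$ and $(C)$, we let $Z_s$ stand for $B_s(x_0)$.

\emph{Step 1: the choice of $q$.} By Fubini's theorem and Chebyshev's inequality, there is $s\in(c_0R,2c_0R)$ such that, with $S=\{\dist(\cdot,\partial Z_s)<2r\}$,
\begin{equation}\label{good}
\|u\|_{\lambda,S}^2+r\int_{\partial Z_s}|u|^2\lesssim\frac rR\,E .
\end{equation}
Let $Q=\Omega\cap Z_s$ in $(B)$, and $Q=Z_s$ otherwise. Let $\nabla q$ be the orthogonal projection of $u$ onto the gradients in $L_2(Q)^d$, so that
\begin{equation}\label{proj}
\int_Q(u-\nabla q)\cdot\nabla\psi\,dx=0\quad\text{for all }\psi\in W^1_2(Q).
\end{equation}
Then $\|\nabla q\|_{L_2(Q)}^2\le E$. Since $\dv u=0$ in $B_R(x_0)$, the function $q$ is admissible in $O_{c_0R}$. It is harmonic in $Q$, and its Neumann data $u\cdot\nu$ vanish on $\partial Q\setminus\partial Z_s$. Lemma \ref{jk} and \eqref{good} give
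\begin{equation}\label{layer}
\int_{\{\delta_Q<2r\}}|\nabla q|^2\,dx+r^2\int_{\{\delta_Q>r\}}|D^2q|^2\,dx\lesssim\frac rR\,E .
\end{equation}

\emph{Step 2: the boundary layer.} We construct a divergence free $v\in W^1_2(Q)^d$ such that
\begin{equation}\label{comp}
u-v\in\mathring W^1_2(Q)^d,\qquad\|v-\nabla q\|_{L_2(Q)}^2+r^2\|Dv\|_{L_2(Q)}^2\lesssim\frac\sigma R\,E .
\end{equation}
Set
\[
\eta=\min\{1,(\delta_Q/r-1)_+\},\quad\zeta=\big(1-\dist(\cdot,\partial Z_s)/(2r)\big)_+,\quad v_0=\eta\nabla q+\zeta u .
\]
Then $u-v_0$ has zero trace on $\partial Q$. The field $h=v_0-\nabla q$ vanishes where $\delta_Q>2r$, and
\[
\dv h=\dv v_0=\nabla\eta\cdot\nabla q+\nabla\zeta\cdot u .
\]
By \eqref{good} and \eqref{layer},
\begin{equation}\label{hbound}
\|h\|_{L_2(Q)}^2+r^2\|Dv_0\|_{L_2(Q)}^2\lesssim\frac rR\,E .
\end{equation}
Writing $h=(v_0-u)+(u-\nabla q)$ and using \eqref{proj}, we see that
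\begin{equation}\label{flux}
\int_Q\big(h\cdot\nabla\psi+\psi\dv h\big)\,dx=0\quad\text{for all }\psi\in W^1_2(Q).
\end{equation}

Cover $\{y\in Q:\delta_Q(y)\le2r\}$ by coordinate cylinders of $Q$, centered on $\partial Q$, with size comparable to $r$ and bounded overlap. Choose Lipschitz functions $\chi_j$ supported in these cylinders, with $0\le\chi_j\le1$, $|\nabla\chi_j|\lesssim1/r$, and $\sum_j\chi_j=1$ on that set. Let $U_j$ be the intersection of the $j$-th cylinder with $Q$. By \eqref{flux}, $\dv(\chi_jh)$ has mean zero in $U_j$. Lemma \ref{bog} gives $b_j\in\mathring W^1_2(U_j)^d$ with $\dv b_j=\dv(\chi_jh)$ and
\[
\|b_j\|_{\lambda,U_j}\lesssim\|h\|_{L_2(U_j)}+r\|\dv h\|_{L_2(U_j)}.
\]
The field $v=v_0-\sum_jb_j$ is divergence free, and it satisfies \eqref{comp} by \eqref{hbound}.

In $(C)$ we modify $v$ once more, so that it vanishes on the obstacle. If $c_1$ is small, then $v=\nabla q$ in $B_{2\sigma}$, and there $|\nabla q|+R|D^2q|\lesssim R^{-d/2}E^{1/2}$. Cut off $\nabla q$ in $B_{2\sigma}\setminus B_\sigma$ and correct the divergence in this annulus by Lemma \ref{bog}. This gives $v_1\in V(B_{2\sigma})$ with $v_1=\nabla q$ in $B_\sigma$ and $\|v_1\|_\lambda^2\lesssim(\sigma/R)^dE$. Replace $v$ by $v-v_1$. Then \eqref{comp} still holds, and $v=0$ in $B_\sigma\supset\bR^d\setminus\Omega$.

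\emph{Step 3: the energy estimate.} In all three configurations, the extension of $w=u-v$ by zero outside $Q$ belongs to $V(\Omega_R(x_0))$. Moreover, $\int_Q\nabla q\cdot\bar w\,dx=0$. Testing the equation for $u$ with $\bar w$ gives
\[
\lambda\int_Q|w|^2\,dx+\fa(w,\bar w)=-\lambda\int_Q(v-\nabla q)\cdot\bar w\,dx-\fa(v,\bar w).
\]
By \eqref{coer} and \eqref{comp}, $\|w\|_\lambda^2\lesssim(\sigma/R)E$. The lemma follows from $u=v+w$ and \eqref{comp}.
\end{proof}

\begin{lemma}\label{iter}
Under Assumption \ref{AN}, in each configuration we have $E(\rho)\lesssim(\rho/R)^\gamma E(R)$ for $\sigma\le\rho\le R$.
\end{lemma}

\begin{proof}
Put $\rho_k=c_0^kR$, $m_k=\rho_k^{-\gamma/2}E(\rho_k)^{1/2}$, and $\varepsilon_k=(\sigma/\rho_k)^{1/2}$. We consider only indices with $\rho_k\ge\sigma$, so that $\sum_k\varepsilon_k\lesssim1$. Let $q_k$ be given by Lemma \ref{darcy} in $B_{\rho_k}(x_0)$. For $k\ge1$, the difference $q_k-q_{k-1}$ is admissible in $O_{\rho_{k+1}}$. Comparing both gradients with $u$, we obtain
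\[
\rho_{k+1}^{-\gamma/2}\|\nabla(q_k-q_{k-1})\|_{L_2(O_{\rho_{k+1}})}\lesssim\varepsilon_km_k+\varepsilon_{k-1}m_{k-1}.
\]
For $j\ge1$, write
\[
u=\nabla q_0+\sum_{k=1}^{j-1}\nabla(q_k-q_{k-1})+(u-\nabla q_{j-1})\quad\text{in }O_{\rho_j}.
\]
Apply \eqref{qdecay} to $q_0$ and to each difference. Lemma \ref{darcy} bounds the last term, and also $rDu$ on $O_{\rho_j}$. The result is
\[
m_j\lesssim m_0+\sum_{k<j}\varepsilon_km_k .
\]
By \eqref{gron}, $m_j\lesssim m_0$. The assertion follows because $E$ is nondecreasing.
\end{proof}

\begin{lemma}\label{point}
Suppose that Assumption \ref{AN} holds. Let $x\in\Omega$ and $\lambda\in\Sigma$, and let $u$ be a $\lambda$-solution in $B_R(x)$.
\begin{enumerate}[$(a)$]
\item If $r\le\rho\le R$, then $\|u\|_{\lambda,B_\rho(x)}\lesssim(\rho/R)^{d/2}\omega(x,\rho,R)\|u\|_{\lambda,B_R(x)}$.
\item If Assumption \ref{AS} also holds, then for any $R>0$,
\[
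|u(x)|\lesssim R^{-d/2}\omega(x,r,R)\|u\|_{\lambda,B_R(x)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e(s)=s^{-d/2}\|u\|_{\lambda,B_s(x)}$. Note that $e(s)\lesssim e(s')$ whenever $s\le s'\lesssim s$. Define
\[
s_1=\min\{R,\max\{\rho,\delta(x)\}\},\qquad s_2=\min\{R,\max\{s_1,R_0\}\}.
\]
We pass from $\rho$ to $R$ in three steps.

First, $e(\rho)\lesssim e(s_1)$. Indeed, either $s_1=\rho$, or $B_{s_1}(x)\subset\Omega$ and Lemma \ref{iter} applies in configuration $(A)$.

Second, $e(s_1)\lesssim\omega(x,\rho,R)e(s_2)$. This is clear if $s_2<8s_1$. Otherwise $s_1=\max\{\rho,\delta(x)\}$ and $s_2=\min\{R,R_0\}$. If $z\in\partial\Omega$ is nearest to $x$, then
\[
B_{s_1}(x)\subset B_{2s_1}(z)\subset B_{s_2/2}(z)\subset B_{s_2}(x),
\]
and configuration $(B)$ gives $e(s_1)\lesssim(s_2/s_1)^{1-\alpha}e(s_2)$.

Third, $e(s_2)\lesssim e(R)$. We may assume that $s_2<R$. Then $\Omega$ is of type (I) or (II), and $s_2=\max\{\rho,\delta(x),R_0\}$. For type (I), either $R\le2\lesssim s_2$, or $u\in V$ and $u=0$ by \eqref{coer}. For type (II), let $s_3=|x|+s_2+1$, so that $1+r\le s_3\lesssim s_2$. If $R<4s_3$ there is nothing to prove. If $R\ge4s_3$, then
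\[
B_{s_2}(x)\subset B_{s_3}(0)\subset B_{R/2}(0)\subset B_R(x),
\]
and we use configuration $(C)$. This proves $(a)$.

For $(b)$, apply Lemma \ref{local} $(b)$ in $B_{\min\{r,R\}}(x)$. If $R>r$, then apply $(a)$ with $\rho=r$.
\end{proof}

\section{Approximated Green functions}\label{S4}

In this section Assumptions \ref{AS} and \ref{AN} are in force, and all statements hold for $\cL^*$ as well. Write $R_\lambda=(\lambda+\cA)^{-1}\bP$. For $y\in\Omega$, $0<\varepsilon<\delta(y)$, and $k\in\{1,\dots,d\}$, the $k$-th column of the approximated Green function $G_\lambda^\varepsilon(\cdot,y)$ is
\[
v=R_\lambda\big(|B_\varepsilon|^{-1}I_{B_\varepsilon(y)}e_k\big),
\]
where $I_U$ is the characteristic function of $U$. Thus $v\in V$ and
\begin{equation}\label{approx}
\lambda\int v\cdot\phi\,dx+\fa(v,\phi)=\frac1{|B_\varepsilon|}\int_{B_\varepsilon(y)}\phi^k\,dx\quad\text{for all }\phi\in V .
\end{equation}
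Given $f$ and $F$ in $L_2$, let $w\in V$ solve the adjoint problem
\begin{equation}\label{adj}
\lambda\int\phi\cdot w\,dx+\fa(\phi,w)=\int(f\cdot\phi+rF:D\phi)\,dx\quad\text{for all }\phi\in V .
\end{equation}
By \eqref{coer} and \eqref{approx},
\begin{gather}
\|w\|_\lambda\lesssim r^2\big(\|f\|_{L_2}+\|F\|_{L_2}\big),\label{wen}\\
\int(f\cdot v+rF:Dv)\,dx=\frac1{|B_\varepsilon|}\int_{B_\varepsilon(y)}w^k\,dx.\label{dual}
\end{gather}
We also need the following inequality for $\phi\in W^1_2(\bR^d)$ and any ball $B$ of radius $\rho$:
\begin{equation}\label{slab}
\|\phi\|_{L_2(B)}\lesssim(\rho/r)^{1/2}\|\phi\|_\lambda .
\end{equation}
It follows by integrating $\int|\phi(x_1,x')|^2\,dx'\le2\|\phi\|_{L_2}\|D\phi\|_{L_2}$ in $x_1$.

\begin{lemma}\label{green}
Let $\lambda\in\Sigma$, $y\in\Omega$, $R>0$, and $0<2\varepsilon\le\min\{\delta(y),R\}$. Then:
\begin{enumerate}[$(a)$]
\item $\|G^\varepsilon_\lambda(\cdot,y)\|_{\lambda,\Omega\setminus B_R(y)}\lesssim r^2R^{-d/2}\omega(y,r,R)$.
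\item If $x\in\Omega$ and $|x-y|=2R$, then
\[
|G_\lambda^\varepsilon(x,y)|\lesssim r^2R^{-d}\min\{1,R/r\}\,\omega(x,r,R)\,\omega(y,r,R).
\]
\item $\|G^\varepsilon_\lambda(\cdot,y)\|_{L_2(B_{4\varepsilon}(y))}\lesssim r\varepsilon^{1-d/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be as in \eqref{approx}. For $(a)$, take $f$ and $F$ that vanish in $B_R(y)$. Then $w$ is a $\lambda$-solution for $\cL^*$ in $B_R(y)$. For $y'\in B_\varepsilon(y)$ we have $B_{R/2}(y')\subset B_R(y)$ and $\delta(y')\ge\delta(y)/2$. Lemma \ref{point} $(b)$ and \eqref{wen} give
\[
|w(y')|\lesssim r^2R^{-d/2}\omega(y,r,R)\big(\|f\|_{L_2}+\|F\|_{L_2}\big).
\]
Now $(a)$ follows from \eqref{dual} by duality.

For $(b)$, note that $B_R(x)$ and $B_R(y)$ are disjoint, so $v$ is a $\lambda$-solution in $B_R(x)$. If $R\ge r$, we combine Lemma \ref{point} $(b)$ with $(a)$. If $R<r$, take $F=0$ and $f$ supported in $B_R(x)$. By \eqref{coer} and \eqref{slab}, $\|w\|_\lambda\lesssim r^2(R/r)^{1/2}\|f\|_{L_2}$. Lemma \ref{local} $(b)$ and \eqref{slab} then give
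\[
\|w\|_{L_\infty(B_\varepsilon(y))}\lesssim R^{-d/2}(R/r)^{1/2}\|w\|_\lambda\lesssim rR^{1-d/2}\|f\|_{L_2}.
\]
By \eqref{dual}, $\|v\|_{L_2(B_R(x))}\lesssim rR^{1-d/2}$. Lemma \ref{local} $(b)$ yields $|v(x)|\lesssim rR^{1-d}$, as required.

Finally, testing \eqref{approx} with $\bar v$ and using \eqref{slab}, we find $\|v\|_\lambda\lesssim r^2\varepsilon^{-d/2}(\varepsilon/r)^{1/2}$. A second application of \eqref{slab} gives $(c)$.
\end{proof}

\begin{lemma}\label{ultra}
For $t>0$, integers $n\ge0$, and $f\in L_2(\Omega)^d$, we have
\[
\|\cA^ne^{-t\cA}\bP f\|_{L_\infty}\lesssim t^{-n-d/4}\|f\|_{L_2}.
\]
\end{lemma}

\begin{proof}
Take $\lambda=1/t$, so that $r=\sqrt t$. Put $T=\lambda R_\lambda$ and $K(y)=r^{-1}|y|^{1-d}I_{B_{2r}}(y)$. We claim that
\begin{equation}\label{Tf}
|Tf|\lesssim K*|f|+r^{-d/2}\|f\|_{L_2}\quad\text{a.e. in }\Omega .
\end{equation}
By truncation, it suffices to consider bounded $f\in L_2$. Let $x\in\Omega$ be a Lebesgue point of $Tf$. The mean of $Tf$ over $B_\varepsilon(x)$ equals
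\[
\lambda\int G_\lambda^{*\varepsilon}(y,x)^\top f(y)\,dy .
\]
For small $\varepsilon$, split this integral into three parts.
\begin{itemize}
\item The part where $|y-x|<4\varepsilon$ is at most $C(\varepsilon/r)\|f\|_{L_\infty}$, by Lemma \ref{green} $(c)$.
\item The part where $4\varepsilon\le|y-x|<2r$ is at most $CK*|f|(x)$, by Lemma \ref{green} $(b)$.
\item The remaining part is at most $Cr^{-d/2}\|f\|_{L_2}$, by Lemma \ref{green} $(a)$ with $R=r$.
\end{itemize}
Here we used $\omega(\cdot,r,R)\le2$ for $R\le r$. Letting $\varepsilon\to0$ proves \eqref{Tf}.

Since $\|K\|_{L_1}\lesssim1$ and $\|Tf\|_{L_2}\lesssim\|f\|_{L_2}$, iteration of \eqref{Tf} gives
\[
|T^df|\lesssim K^{*d}*|f|+r^{-d/2}\|f\|_{L_2},
\]
where $K^{*d}$ is the $d$-fold convolution. We have $K\in L_{2d/(2d-1)}$, so Young's inequality and scaling give $\|K^{*d}\|_{L_2}\lesssim r^{-d/2}$. Hence $\|T^df\|_{L_\infty}\lesssim t^{-d/4}\|f\|_{L_2}$. To conclude, write
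\[
\cA^ne^{-t\cA}\bP=T^d(1+t\cA)^d\cA^ne^{-t\cA}\bP
\]
and use the analyticity of the semigroup in $H$.
\end{proof}

\section{Proofs of main theorems}\label{S5}

For $t>0$, let $\Gamma$ be the boundary of $\{\lambda\in\Sigma:|\lambda|\ge1/t\}$, oriented upward. On $\Gamma$ we have $r\le\sqrt t$ and $|e^{\lambda t}|\lesssim e^{-c|\lambda|t}$. For $f\in L_2(\Omega)^d$,
\begin{equation}\label{contour}
\partial_t^ne^{-t\cA}\bP f=\frac1{2\pi i}\int_\Gamma\lambda^ne^{\lambda t}R_\lambda f\,d\lambda,
\end{equation}
with convergence in $L_2$.

\begin{proof}[Proof of Theorem \ref{T1}]
We first construct $G$. For $f\in L_2(\Omega)^d$, the field $\cA^ne^{-t\cA}\bP f$ is a solution with force $\cA^{n+1}e^{-t\cA}\bP f$ in every ball. By Lemmas \ref{ultra} and \ref{local} $(a)$, it has a version that is bounded and H\"older continuous on $\bR^d$ and vanishes outside $\Omega$. Its H\"older norm is at most a multiple of $\|f\|_{L_2}$, locally uniformly in $t>0$. The same holds for $\cA^*$. The Riesz representation theorem therefore gives $g^k_{t,y}\in H$ such that
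\[
\int_\Omega g^k_{t,y}\cdot f\,dx=(e^{-t\cA^*}\bP f)^k(y)\quad\text{for all }f\in L_2(\Omega)^d .
\]
We have $\|g^k_{t,y}\|_{L_2}\lesssim t^{-d/4}$. The map $y\mapsto g^k_{t,y}$ is continuous in $L_2$ and vanishes for $y\notin\Omega$. The semigroup law gives $g^k_{t,y}=e^{-(t-s)\cA}g^k_{s,y}$ for $0<s<t$.

Define the $k$-th column of $G(t,\cdot,y)$ to be the continuous version of $g^k_{t,y}$. By the properties just listed, $G$ is jointly continuous and smooth in $t$. Lemma \ref{ultra} with $s=t/2$ gives
\begin{equation}\label{diag}
|\partial_t^nG(t,x,y)|\lesssim t^{-n-d/2}.
\end{equation}
For $f,\phi\in C_0^\infty(\Omega)^d$,
\[
\iint\phi(x)\cdot G(t,x,y)f(y)\,dy\,dx=\int f\cdot e^{-t\cA^*}\bP\phi\,dy=\int\phi\cdot e^{-t\cA}\bP f\,dx .
\]
The same construction gives $G^*$, and this identity shows that $G(t,x,y)=G^*(t,y,x)^\top$. In particular, $G(t,x,\cdot)\in L_2$, and $G$ is the Green function.

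If $|x-y|\le2\sqrt t$, then $i)$ follows from \eqref{diag}. Let $x,y\in\Omega$ with $2R:=|x-y|>2\sqrt t$. Apply \eqref{contour} to $f=|B_\varepsilon|^{-1}I_{B_\varepsilon(y)}e_k$, where $2\varepsilon\le\min\{\delta(y),R\}$. For $\lambda\in\Gamma$,
\[
\omega(\cdot,r,R)\le(\sqrt t/r)\,\omega(\cdot,\sqrt t,R).
\]
Hence Lemma \ref{green} $(b)$ gives $|G^\varepsilon_\lambda(x,y)|\lesssim t\,\Phi_\alpha(t,x,y)$ on $\Gamma$, and so
\[
\Big|\frac1{|B_\varepsilon|}\int_{B_\varepsilon(y)}\partial_t^nG(t,x,y')\,dy'\Big|\lesssim t\,\Phi_\alpha(t,x,y)\int_\Gamma|\lambda|^ne^{-c|\lambda|t}\,|d\lambda|\lesssim t^{-n}\Phi_\alpha(t,x,y).
\]
This holds for a.e.\ $x$ in the region considered, and then for every such $x$ by continuity. Letting $\varepsilon\to0$ proves $i)$.

If $\Omega$ is bounded, Poincar\'e's inequality gives $\|e^{-t\cA}\|_{H\to H}\le e^{-2ct}$ for some $c>0$. For $t\ge1$, write $g^k_{t,y}=e^{-\cA/4}e^{-(t-1/2)\cA}g^k_{1/4,y}$. Lemma \ref{ultra} gives $|\partial_t^nG|\lesssim e^{-2ct}$. Since $\Phi_\alpha\gtrsim t^{-d/2}$ for $t\ge1$ and $x,y\in\Omega$, this proves $i)$ with the extra factor $e^{-ct}$.

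To prove $ii)$, note that $\Phi_\alpha(t,x,y)$ changes by at most a bounded factor when $x$ or $y$ moves by at most $\sqrt t$. Each column of $\partial_t^nG(t,\cdot,y)$ is a solution in $B_{\ell_t/2}(x)$, whose force is the corresponding column of $-\partial_t^{n+1}G(t,\cdot,y)$. Lemma \ref{local} $(a)$ and $i)$ give the bound for the difference in $x$. The bound for the difference in $y$ follows by symmetry. Applying the same argument to $\Delta^y_{h'}\partial_t^nG(t,\cdot,y)$, with $ii)$ in place of $i)$, gives $iii)$. In a bounded domain, the exponential factor is preserved in both steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $f\in L_2(\Omega)^d$, we have $e^{-t\cA}\bP f\to\bP f$ in $L_2$ as $t\to0$. Passing to a sequence that converges a.e., we obtain, for a.e.\ $x\in\Omega$ outside the support of $f$,
\begin{equation}\label{Pker}
|\bP f(x)|\le C\int_\Omega\Big(2+\frac{|x-y|}{\delta(x)}\Big)^{1-\alpha}\Big(2+\frac{|x-y|}{\delta(y)}\Big)^{1-\alpha}\frac{|f(y)|}{|x-y|^d}\,dy .
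\end{equation}

Let $z$, $R$, and $q$ be as in Assumption \ref{AN}. Put
\[
m=R^{-d/2}\|\nabla q\|_{L_2(\Omega_R(z))},\qquad s=R/(4N),\qquad U=\Omega\cap(Z_{2s}\setminus\overline{Z_s}).
\]
Subtract from $q$ its mean over $\Omega\cap Z_{3s}$. Moser's local bound, applied after flattening and even reflection, together with Poincar\'e's inequality, gives $|q|\le CRm$ in $\Omega\cap Z_{2s}$.

Choose $\eta\in C_0^\infty(Z_{2s})$ with $\eta=1$ on $Z_s$ and $|\nabla\eta|\le C/R$. The equation for $q$ shows that $\nabla\eta\cdot\nabla q$ has mean zero in $U$. By Lemma \ref{bog}, there is $b\in\mathring W^1_2(U)^d$ with
\[
\dv b=\nabla\eta\cdot\nabla q,\qquad\|b/\delta\|_{L_2(U)}\le CR^{d/2-1}m .
\]
The extension of $\eta\nabla q-b$ by zero is divergence free in $\bR^d$. Translating it in the direction $e_d$ and mollifying shows that it belongs to $H$. Also $\bP\nabla(\eta q)=0$. Therefore
\[
\eta\nabla q-b=-\bP f,\qquad\text{where }f=b+q\nabla\eta .
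\]

The field $f$ vanishes outside $\overline U$. Since $\delta\le R$ on $U$ and $\alpha>0$,
\[
\int_U|f|\Big(\frac R\delta\Big)^{1-\alpha}dy\le R\int_U\frac{|b|}\delta\,dy+Cm\int_U\Big(\frac R\delta\Big)^{1-\alpha}dy\le CR^dm .
\]
Thus \eqref{Pker} gives
\[
|\nabla q|\le C(R/\delta)^{1-\alpha}m\quad\text{in }\Omega_{s/2}(z).
\]
Let $\rho\le cR$ with $c$ small. Any two points of $\Omega_{2\rho}(z)$ can be joined by two vertical segments and a third segment at distance at least $c\rho$ from $\partial\Omega$, all of length at most $C\rho$. Integrating along this path, we find that the oscillation of $q$ on $\Omega_{2\rho}(z)$ is at most $C\rho^\alpha R^{1-\alpha}m$. Caccioppoli's inequality now yields the estimate in Assumption \ref{AN}. For $cR<\rho\le R$ that estimate is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $\rho=\sqrt t$ and $R=|x-y|/2$. If $R\le\rho$, the assertion follows from the boundedness of the semigroup in $H$.

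Let $R>\rho$, $\lambda\in\Gamma$, and $v=R_\lambda f$. Let $w$ solve \eqref{adj} with data $(\tilde f,F)$ that vanish in $B_R(y)$. By Lemma \ref{point} $(a)$ and \eqref{wen},
\[
\Big|\int(\tilde f\cdot v+rF:Dv)\Big|=\Big|\int f\cdot w\Big|\lesssim r^2\Big(\frac\rho R\Big)^{d/2}\omega(y,\rho,R)\|f\|_{L_2}\big(\|\tilde f\|_{L_2}+\|F\|_{L_2}\big).
\]
This bounds $\|v\|_{\lambda,\Omega\setminus B_R(y)}$. Since $v$ is a $\lambda$-solution in $B_R(x)$, a second application of Lemma \ref{point} $(a)$ gives
\[
\|v\|_{L_2(B_\rho(x))}\lesssim r^2(\rho/R)^d\,\omega(x,\rho,R)\,\omega(y,\rho,R)\|f\|_{L_2}.
\]
Inserting this in \eqref{contour} with $n=0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
In cases $(a)$--$(d)$, Theorem \ref{TA} below allows us to apply Theorem \ref{T1} with $\alpha=1$. In case $(a)$ we may also take $\mu=1$, which gives the gradient bounds. In an exterior domain we have $R_0\le1$, so $\omega(\cdot,\sqrt t,\cdot)\le2$ for $t\ge1$, whatever $\alpha$ is. The last estimate is Young's inequality, because for $1<s\le\infty$ the function $(\sqrt t+|\cdot|)^{-d}$ has $L_s(\bR^d)$ norm $C_st^{-\frac d2(1-\frac1s)}$.
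\end{proof}

\section{Appendix}

We collect the known elliptic estimates that imply the two assumptions. For domains of type (I) or (II), we decrease $R_0$ if necessary.

\begin{theorem}\label{TA}
Assumption \ref{AS} holds in the following cases:
\begin{enumerate}[$(a)$]
\item $d=2$, with arbitrary coefficients and arbitrary $\Omega$, for some $\mu>0$;
\item $d=3$ and $\cL=\Delta$, with arbitrary $\Omega$, for some $\mu>0$;
\item the coefficients are in VMO and $\Omega$ is a bounded $C^1$ domain, for every $\mu<1$;
\item $\cL=\Delta$ and $\Omega$ is a bounded or exterior $C^{1,\beta}$ domain, for $\mu=1$.
\end{enumerate}
Assumption \ref{AN} holds for some $\alpha>0$ in every $\Omega$. It holds with $\alpha=1$ in $\bR^d$, in bounded convex domains, and in bounded or exterior $C^{1,\beta}$ domains.
\end{theorem}

\begin{proof}
By Caccioppoli's inequality \cite{GM} and a covering argument, it suffices to prove the estimate in Assumption \ref{AS} for interior balls and for balls centered on $\partial\Omega$, with $R\av{Du}_{B_R}$ added on the right.

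For $(a)$, let $z\in\partial\Omega$, and let $\eta$ and $U$ be as in the proof of Theorem \ref{T2}, for any sufficiently small $s$. Test the equation with $\eta\bar u-b$, where $b\in\mathring W^1_2(U)^d$ solves $\dv b=\nabla\eta\cdot\bar u$. Poincar\'e's inequality in $U$ gives
\[
\int_{Z_s}|Du|^2\,dx\le C\int_{Z_{2s}\setminus Z_s}|Du|^2\,dx .
\]
The same inequality holds for interior balls of any radius, after subtracting from $u$ its mean over the annulus. Hole filling gives $\int_{B_\rho}|Du|^2\le C(\rho/R)^{2\mu}\int_{B_R}|Du|^2$ for some $\mu>0$. Morrey's lemma applies because $d=2$.

For $(b)$ and $(c)$, we use the local estimate
\begin{equation}\label{w1p}
\Big(R^{-d}\int_{B_{R/2}}|Du|^p\,dx\Big)^{1/p}\le C\big(R^{-1}\av u_{B_R}+\av{Du}_{B_R}\big)
\end{equation}
with $p>d$, followed by Morrey's inequality. In case $(b)$, the $W^1_p$ estimates of \cite{BS,MW} give \eqref{w1p} at the boundary for some $p>3$, with $p$ and $C$ depending only on $M$; see the localized statement in \cite[Section 2]{Sh26}. In case $(c)$, \eqref{w1p} holds for every $p<\infty$ and $R\le R_0$, by localizing the $W^1_p$ estimates of \cite{CL,DK}.

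Case $(d)$ is the boundary Schauder estimate \cite{GM}. In $(b)$ and $(d)$, the interior estimates for $\cL=\Delta$ hold at every scale. Each of the four classes is stable under transposition of the coefficients.

For Assumption \ref{AN}, flatten the boundary, reflect $q$ evenly, and apply the De Giorgi--Nash theorem and Caccioppoli's inequality. This gives some $\alpha>0$. The value $\alpha=1$ follows from the bound
\[
\|\nabla q\|_{L_\infty(\Omega_{R/4}(z))}\le CR^{-d/2}\|\nabla q\|_{L_2(\Omega_R(z))}.
\]
In $C^{1,\beta}$ domains this is the Schauder estimate for the Neumann problem. In convex domains it is the case $p=2$ of the gradient bound of Banerjee--Lewis \cite{BL}. In $\bR^d$ the assumption is vacuous.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} K. Abe and Y. Giga, Analyticity of the Stokes semigroup in spaces of bounded functions, Acta Math. 211 (2013).
\bibitem{Au} P. Auscher, Regularity theorems and heat kernel for elliptic operators, J. London Math. Soc. 54 (1996).
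\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987).
\bibitem{BL} A. Banerjee and J. L. Lewis, Gradient bounds for $p$-harmonic systems with vanishing Neumann (Dirichlet) data in a convex domain, Nonlinear Anal. 100 (2014).
\bibitem{BG} T. Binz and A. Gaudin, The $L^1$-Stokes semigroup, arXiv:2609.08715.
\bibitem{BS} R. M. Brown and Z. Shen, Estimates for the Stokes operator in Lipschitz domains, Indiana Univ. Math. J. 44 (1995).
\bibitem{CDK} J. Choi, H. Dong, and D. Kim, Green functions of conormal derivative problems for stationary Stokes system, arXiv:1804.10588.
\bibitem{CL} J. Choi and K.-A. Lee, The Green function for the Stokes system with measurable coefficients, Commun. Pure Appl. Anal. 16 (2017).
\bibitem{DS} W. Dan and Y. Shibata, On the $L_q$--$L_r$ estimates of the Stokes semigroup in a two dimensional exterior domain, J. Math. Soc. Japan 51 (1999).
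\bibitem{DK} H. Dong and D. Kim, Weighted $L_q$-estimates for stationary Stokes system with partially BMO coefficients, J. Differential Equations 264 (2018).
\bibitem{Ga} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier--Stokes Equations, 2nd ed., Springer, 2011.
\bibitem{GS} J. Geng and Z. Shen, Resolvent estimates in $L^\infty$ for the Stokes operator in nonsmooth domains, arXiv preprint, 2024.
\bibitem{GM} M. Giaquinta and G. Modica, Nonlinear systems of the type of the stationary Navier--Stokes system, J. Reine Angew. Math. 330 (1982).
\bibitem{GW} M. Gr\"uter and K.-O. Widman, The Green function for uniformly elliptic equations, Manuscripta Math. 37 (1982).
\bibitem{Ha} L. Haardt, $L^p$-extrapolation via non-local decay estimates: theory and applications to the generalized Stokes operator with rough coefficients, arXiv:2609.10427.
\bibitem{HK} S. Hofmann and S. Kim, The Green function estimates for strongly elliptic systems of second order, Manuscripta Math. 124 (2007).
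\bibitem{Iw} H. Iwashita, $L_q$--$L_r$ estimates for solutions of the nonstationary Stokes equations in an exterior domain and the Navier--Stokes initial value problems in $L_q$ spaces, Math. Ann. 285 (1989).
\bibitem{JK} D. Jerison and C. Kenig, The Neumann problem on Lipschitz domains, Bull. Amer. Math. Soc. 4 (1981).
\bibitem{KK} K. Kang and S. Kim, Global pointwise estimates for Green's matrix of second order elliptic systems, J. Differential Equations 249 (2010).
\bibitem{KLLT} K. Kang, B. Lai, C.-C. Lai, and T.-P. Tsai, The Green tensor of the nonstationary Stokes system in the half space, Comm. Math. Phys. 399 (2023).
\bibitem{Ke} C. Kenig, Harmonic Analysis Techniques for Second Order Elliptic Boundary Value Problems, CBMS 83, Amer. Math. Soc., 1994.
\bibitem{Ma} P. Maremonti, A remark on the Stokes problem with initial data in $L^1$, J. Math. Fluid Mech. 13 (2011).
\bibitem{MW} M. Mitrea and M. Wright, Boundary value problems for the Stokes system in arbitrary Lipschitz domains, Ast\'erisque 344 (2012).
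\bibitem{Os} C. W. Oseen, Neuere Methoden und Ergebnisse in der Hydrodynamik, Leipzig, 1927.
\bibitem{Sh17} Z. Shen, Boundary estimates in elliptic homogenization, Anal. PDE 10 (2017).
\bibitem{Sh22} Z. Shen, Compactness and large-scale regularity for Darcy's law, J. Math. Pures Appl. 163 (2022).
\bibitem{Sh26} Z. Shen, Resolvent estimates for the Stokes operator in a three-dimensional Lipschitz domain, arXiv:2609.02552.
\bibitem{So} V. A. Solonnikov, On nonstationary Stokes problem and Navier--Stokes problem in a half-space with initial data nondecreasing at infinity, J. Math. Sci. 114 (2003).
\bibitem{To} P. Tolksdorf, On off-diagonal decay properties of the generalized Stokes semigroup with bounded measurable coefficients, J. Elliptic Parabol. Equ. 7 (2021).
\bibitem{TW} P. Tolksdorf and K. Watanabe, The Navier--Stokes equations in exterior Lipschitz domains: $L^p$-theory, J. Differential Equations 269 (2020).
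\bibitem{Wa} X.-J. Wang, Schauder estimates for elliptic and parabolic equations, Chinese Ann. Math. Ser. B 27 (2006).
\end{thebibliography}

\end{document}
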